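\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\ph}{\varphi}

\title{Relative hyperbolicity and elementary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sela and Andr\'e proved that hyperbolicity is a first-order invariant of finitely generated groups. We prove the corresponding theorem for relative hyperbolicity, allowing torsion and arbitrary peripheral subgroups: if a finitely generated group $\Gamma$ is hyperbolic relative to $P_1,\ldots,P_n$, then every finitely generated model of its $\forall\exists$-theory is hyperbolic relative to subgroups of ultrapowers of the $P_i$. We also prove that every elementary subgroup of $\Gamma$ is relatively quasiconvex. Both results rest on a finite hierarchy for limit groups over an arbitrary acylindrical action.
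\end{abstract}

\section{Introduction}

Two groups are \emph{elementarily equivalent} if they satisfy the same first-order sentences. Sela \cite{Sel06} and Kharlampovich--Myasnikov \cite{KM06} solved Tarski's problem by showing that non-abelian free groups cannot be told apart in this way. First-order logic does, however, detect negative curvature. The following was proved by Sela for torsion-free groups and by Andr\'e in general.

\begin{thm}[{\cite[Theorem 7.10]{Sel09}, \cite[Theorem 1.2]{And20}}]\label{selaandre}
A finitely generated group which is elementarily equivalent to a hyperbolic group is hyperbolic.
\end{thm}

There are parallel results for subgroups. A subgroup is \emph{elementary} if its inclusion preserves the truth of all first-order formulas. Perin showed that a torsion-free hyperbolic group is a tower over each of its elementary subgroups \cite{Per11}. Perez extended this to \emph{toral} relatively hyperbolic groups, the torsion-free groups hyperbolic relative to abelian subgroups, with the following consequence.

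\begin{thm}[{\cite{Per20}}]\label{perez}
An elementary subgroup of a toral relatively hyperbolic group is toral relatively hyperbolic.
\end{thm}

This raises the question of whether first-order logic detects relative hyperbolicity itself. The proofs of the theorems above use equational noetherianity and forms of the co-Hopf property. Neither is available in general, since any finitely generated group can be a peripheral subgroup. We answer the question with no assumption on torsion or on the peripheral subgroups. Recall that a $\forall\exists$ sentence is one of the form $\forall\bar x\,\exists\bar y\ \theta(\bar x,\bar y)$ with $\theta$ quantifier-free.

\begin{mthm}
Let $\Gamma$ be a finitely generated group which is hyperbolic relative to $P_1,\ldots,P_n$, and let $G$ be a finitely generated group.
\begin{enumerate}
\item[(1)] If $G$ satisfies every $\forall\exists$ sentence true in $\Gamma$, then $G$ is hyperbolic relative to finitely many subgroups, each of which embeds in an ultrapower of some $P_i$.
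\item[(2)] Let $Q_1,\ldots,Q_n\leq G$. If $(G,Q_1,\ldots,Q_n)$ satisfies every $\forall\exists$ sentence true in $(\Gamma,P_1,\ldots,P_n)$, in the language of groups with $n$ unary predicates, then $G$ is hyperbolic relative to $Q_1,\ldots,Q_n$.
\end{enumerate}
\end{mthm}

Part (2) says that relative hyperbolicity is a first-order property of a finitely generated group together with its peripheral subgroups. In the pure language of groups we obtain the following.

\begin{cor}\label{maincor}
Let $\Gamma$ and $G$ be as in part (1). For instance, they may be elementarily equivalent.
\begin{enumerate}
\item[(1)] If each $P_i$ satisfies a universal sentence which fails in $\Gamma$, then $G$ is hyperbolic relative to proper subgroups.
\item[(2)] If the $P_i$ are all virtually abelian, all virtually nilpotent, or all virtually solvable, then $G$ is hyperbolic relative to subgroups of the same kind. In the first two cases $G$ is finitely presented.
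\item[(3)] If $\Gamma$ is toral relatively hyperbolic, then so is $G$.
\end{enumerate}
\end{cor}

Part (2) of the corollary applies to all lattices in rank one simple Lie groups with finite center. The hypothesis in part (1) cannot be dropped. By Andr\'e--Fruchter \cite{AF22}, a torsion-free acylindrically hyperbolic group $G$ has the same $\forall\exists$-theory as $\Gamma=G*\Z$, which is hyperbolic relative to $G$. One may take for $G$ the right-angled Artin group on a path with four vertices, and this is not hyperbolic relative to proper subgroups \cite{BDM09}.

The case $n=0$ gives a new proof of Theorem \ref{selaandre} under a weaker hypothesis. Andr\'e assumes that the two $\forall\exists$-theories are equal. From one inclusion he deduces that $G$ embeds in a hyperbolic group, and that $G$ is hyperbolic when $\Gamma$ is locally hyperbolic \cite{And20}.

Our second theorem extends Theorem \ref{perez}. A subgroup $G\leq\Gamma$ is \emph{algebraically closed} if every finite system of equations with coefficients in $G$ that has a solution in $\Gamma$ has one in $G$. Elementary subgroups are algebraically closed.

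\begin{thm}\label{closed}
Every algebraically closed subgroup of a finitely generated relatively hyperbolic group is relatively quasiconvex.
\end{thm}

The subgroup is not assumed to be finitely generated.

Our proofs use neither towers nor preretractions, and they do not determine which relatively hyperbolic groups are elementarily equivalent. We place $G$ inside a relatively hyperbolic group in which it is algebraically closed, and then apply Theorem \ref{closed}. Both steps depend on Theorem \ref{hierarchy}, which gives a finite hierarchy for limit groups over any acylindrical action.

That theorem builds on Sela's shortening argument and descending chain condition \cite{Sel09}, as developed by Reinfeldt--Weidmann \cite{RW19}, Jaligot--Sela \cite{JS10} and Groves--Hull \cite{GH19}. The closest earlier results are those of Jaligot--Sela for free products, and Groves--Hull's reduction of equational noetherianity to non-divergent sequences. Embeddings of limit groups in relatively hyperbolic groups were obtained in the toral case by Kharlampovich--Myasnikov \cite{KM12}, and for non-divergent limit groups in \cite{GH19}. Deriving relative hyperbolicity from a hierarchy goes back to Dahmani \cite{Dah03}. The model for Theorem \ref{closed} is the observation that a finitely generated algebraically closed subgroup of a finitely presented group is a retract \cite{MR14}, together with the relative quasiconvexity of retracts used in \cite{Per20}.

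\subsection{Ultrapowers, cusps, and envelopes}

Let $\Gamma=\langle S\rangle$, with $S$ finite, be hyperbolic relative to $P_1,\ldots,P_n$. The $P_i$ are finitely generated and almost malnormal \cite{Osi06a}. Finite peripheral subgroups can be added or discarded, so we take the $P_i$ to be infinite. The \emph{relative Cayley graph} $X$ is the Cayley graph for $S\sqcup P_1\sqcup\cdots\sqcup P_n$. It is hyperbolic, and $\Gamma$ acts on it acylindrically \cite[Proposition 5.2]{Osi16}. A subgroup $G$ is \emph{relatively quasiconvex} if the vertices of geodesics of $X$ with endpoints in $G$ stay a bounded distance from $G$ in the word metric of $S$. We use the following standard facts.

\begin{itemize}
\item[(R1)] A subgroup with no loxodromic element is finite or parabolic. A subgroup with a loxodromic element is virtually cyclic or contains a non-abelian free group.
\item[(R2)] The maximal virtually cyclic subgroup containing a loxodromic element can be added to the peripheral structure \cite[Corollary 1.7]{Osi06b}. Virtually cyclic peripheral subgroups can be discarded \cite[Theorem 2.40]{Osi06a}.
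\item[(R3)] The infinite intersections of a relatively quasiconvex subgroup $G$ with conjugates of the $P_i$ form finitely many $G$-conjugacy classes, and $G$ is hyperbolic relative to representatives of these classes \cite[Theorem 9.1]{Hru10}.
\end{itemize}

Fix a non-principal ultrafilter $\omega$ on $\N$. We write $Y^*$ for the ultrapower of $Y$, and put $U=\Gamma^*\supseteq\Gamma$. The finitely generated subgroups of $U$ are the \emph{$\Gamma$-limit groups}. The next definition makes sense for any acylindrical action of a group $\Gamma$ on a connected hyperbolic graph $X$.

\begin{dfn}
An element $g=(g_k)\in U$ is \emph{loxodromic} if $\omega$-almost every $g_k$ is. We then let $M(g)\leq U$ be the ultraproduct of the maximal virtually cyclic subgroups containing the $g_k$. A subgroup of $U$ is \emph{lineal} if it is contained in some $M(g)$.
\end{dfn}

The letter $M$ always denotes a group of the form $M(g)$. By \cite[Lemma 6.5, Corollary 6.6]{DGO17}, \cite[Lemma 6.8]{Osi16} and \L o\'s's theorem, there is a constant $C$ with the following properties.
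\begin{itemize}
\item[(L1)] Each $M$ has a normal subgroup $Z_M\cong\Z^*$ of index at most $C$ whose non-trivial elements are loxodromic. A subgroup $M^+$ of index at most $2$ centralizes $Z_M$, and the other elements of $M$ invert $Z_M$.
\item[(L2)] Distinct groups $M$, $M'$ have finite intersection. An element of $U$ which conjugates an infinite subgroup of $M$ into $M$ belongs to $M$.
\end{itemize}
In particular, a subgroup of $M$ of order greater than $C$ is infinite and meets $Z_M$ non-trivially.

In the relatively hyperbolic case, a \emph{cusp} is a conjugate in $U$ of some $P_i^*$. Let $\cE$ be the family consisting of the cusps and the groups $M$. After increasing $C$, \cite[Lemma 3.1]{GL15} and \L o\'s's theorem give:
\begin{itemize}
\item[(L3)] Distinct members of $\cE$ share at most $C$ elements, each member is its own normalizer, and the $P_i^*$ are pairwise non-conjugate. Every infinite virtually cyclic subgroup of $U$ lies in a member of $\cE$.
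\end{itemize}

\begin{dfn}\label{envdef}
An \emph{envelope} of a subgroup $H\leq U$ is a finitely generated group $L\geq H$, hyperbolic relative to a finite family $\cN$ of infinite subgroups, together with a morphism $\rho:L\to U$ extending the inclusion of $H$, such that
\begin{enumerate}
\item[(a)] $\rho$ is injective on finite subgroups;
\item[(b)] $\rho$ embeds each member of $\cN$ in a member of $\cE$; and
\item[(c)] every element of $H$ which has infinite order and lies in a cusp is parabolic in $L$.
\end{enumerate}
\end{dfn}

By (c) and (R1), a subgroup of $H$ contained in a cusp is finite or parabolic in $L$.

\subsection{Proof of the main theorem}

Besides Theorem \ref{closed}, which is proved in \S\ref{secqc}, we need the following result, proved in \S\ref{secenv}.

\begin{prop}\label{envelope}
If $\Gamma$ is finitely generated and relatively hyperbolic, then every finitely generated subgroup of $U=\Gamma^*$ has an envelope.
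\end{prop}

\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{ecembed} we may regard $G$ as a subgroup of $U$ in such a way that every existential formula with parameters in $G$ which holds in $U$ holds in $G$. In case (2) the formulas may involve the predicates, and $Q_i=G\cap P_i^*$.

Let $(L,\cN,\rho)$ be an envelope of $G$. If a finite system of equations over $G$ has a solution in $L$, then applying $\rho$ gives one in $U$, so there is one in $G$. By Theorem \ref{closed}, $G$ is relatively quasiconvex in $L$. By (R3) it is hyperbolic relative to its infinite intersections with maximal parabolic subgroups of $L$. By (b), each of these lies in a member of $\cE$.

Suppose that such a peripheral subgroup $A$ lies in some $M$. It is finitely generated, so $A\cap Z_M\cong\Z^r$ for some $r$. Let $p>C$ be prime. Since $Z_M/pZ_M$ has order $p$, if $r\geq2$ then some $b\in A\cap Z_M$ is a $p$-th power in $Z_M$ but not in $A\cap Z_M$. The equation $x^p=b$ has a solution $x\in G$. It commutes with $b$, so $x\in A$ by almost malnormality, and $x\in Z_M$ because $p>[M:Z_M]$. This is a contradiction. So $A$ is virtually cyclic, and we discard it by (R2).

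The remaining peripheral subgroups lie in cusps, which proves (1).

We can identify these subgroups exactly. If $E$ is a cusp and $G\cap E$ is infinite, then $G\cap E$ lies in a maximal parabolic subgroup $N$ of $L$. By (b) and (L3) we have $\rho(N)\leq E$, so $G\cap N=G\cap E$. Hence $G$ is hyperbolic relative to representatives of the conjugacy classes of infinite groups $G\cap E$, with $E$ a cusp.

In case (2), let $E=uP_i^*u^{-1}$ be such a cusp, and choose distinct $g_0,\ldots,g_C\in G\cap E$. The formula $\exists x\bigwedge_j x^{-1}g_jx\in P_i$ holds in $U$, so it has a witness $g\in G$. By (L3), $E=gP_i^*g^{-1}$, and so $G\cap E=gQ_ig^{-1}$. The infinite groups $Q_i$ are pairwise non-conjugate, again by (L3), so they form a set of representatives.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
A subgroup of $P_i^*$ satisfies the universal sentences true in $P_i$, and $G$ satisfies the existential sentences true in $\Gamma$. This gives (1). If $P_i$ has a finite-index subgroup satisfying a law, then so does every subgroup of $P_i^*$. A finitely generated group hyperbolic relative to finitely presented subgroups is finitely presented, so (2) follows. For (3), note also that torsion-freeness is expressed by universal sentences.
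\end{proof}

\section{First-order logic}

A subset of an ultrapower is \emph{internal} if it is an ultraproduct of subsets. Sets defined with parameters by first-order formulas are internal. Every non-empty internal subset of $\N^*$ has a least element. We also use \emph{countable saturation}: if every finite subfamily of a countable family of internal sets has non-empty intersection, then so does the whole family.

\begin{lem}\label{ecembed}
Let $G$ and $\Gamma$ be structures in a finite language, with $G$ countable, and suppose that $G$ satisfies every $\forall\exists$ sentence true in $\Gamma$. Then $G$ embeds in $\Gamma^*$ so that every existential formula with parameters in $G$ which holds in $\Gamma^*$ holds in $G$.
\end{lem}

\begin{proof}
Assign a variable to each element of $G$, and consider all universal formulas satisfied by these elements. A finite conjunction $\theta(\bar x)$ of them is satisfiable in $\Gamma$, since otherwise $\forall\bar x\,\neg\theta(\bar x)$ would be equivalent to a $\forall\exists$ sentence true in $\Gamma$ and false in $G$. By saturation they can all be satisfied at once in $\Gamma^*$. The resulting map preserves universal formulas, as required.
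\end{proof}

\begin{lem}\label{retraction}
If $G$ is an algebraically closed subgroup of a finitely generated group $\Gamma$, then there is a morphism $r:\Gamma\to G^*$ which is the identity on $G$.
\end{lem}

\begin{proof}
Enumerate the equations with coefficients in $G$ satisfied by a finite generating tuple of $\Gamma$. Let $\bar x_k$ be a solution in $G$ of the first $k$ of them, and send the generating tuple to $(\bar x_k)_k$.
\end{proof}

\begin{lem}[{\cite{BMR97}}]\label{noetherian}
A virtually abelian group $M$, finitely generated or not, is equationally noetherian: every system of equations in finitely many variables with coefficients in $M$ has the same solutions in $M$ as some finite subsystem.
\end{lem}

\section{$\Gamma$-limit groups and $\R$-trees}

In this section, in \S\ref{secshort} and in \S\ref{sechier}, $\Gamma$ is any group acting acylindrically on a connected $\delta$-hyperbolic graph $X$. Then $U$ acts on $X^*$, whose distance $d$ takes values in $\N^*$. Put $\|u\|=\min_{x\in X^*}d(x,ux)$. The elements of $\N\subset\N^*$ are called \emph{finite}.

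\begin{dfn}
A finitely generated subgroup $K\leq U$ is \emph{bounded} if there is $x\in X^*$ with $d(x,kx)$ finite for all $k\in K$. For $H\leq U$, let $\cH(H)$ be the family of infinite, finitely generated, bounded subgroups of $H$ which are not lineal. Let $\cA$ be the family of subgroups of $U$ which are lineal or virtually cyclic, where finite groups count as virtually cyclic.

A morphism $H\to U$ is \emph{inner on} a subgroup $K\leq H$ if it agrees on $K$ with conjugation by an element of $U$.
\end{dfn}

An element of $\Gamma$ which is not loxodromic has bounded orbits \cite[Lemma 2.2]{Bow08}, so it moves some point a distance bounded in terms of $\delta$. Hence every virtually cyclic subgroup of $U$ is lineal or bounded. A non-loxodromic element of $H$ of infinite order generates a member of $\cH(H)$.

Fix $o\in X^*$ and an infinite $\lambda\in\N^*$. Let $\widehat T$ be the asymptotic cone of $X$ based at $o$ with scale $\lambda$. This is an $\R$-tree, and the group $U_0$ of elements $u$ with $d(o,uo)/\lambda$ finite acts on it. The translation length of $u\in U_0$ is the standard part of $\|u\|/\lambda$. Each $M$ has a uniformly quasigeodesic axis in $X^*$, whose trace $\ell_M$ in $\widehat T$ is a line or is empty. The group $M^+\cap U_0$ acts on $\ell_M$ by translations.

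\begin{lem}[{Compare \cite[\S4]{GH19}}]\label{arcs}
After increasing $C$, independently of $o$ and $\lambda$, the following hold for all $A\leq U_0$.
\begin{enumerate}
\item[(1)] If $|A|>C$ and $A$ fixes a non-degenerate arc $I\subset\widehat T$ pointwise, then $A\leq M^+$ and $I\subset\ell_M$ for some $M$. Moreover, every translation of $\ell_M$ is realized by an element of $Z_M\cap U_0$.
\item[(2)] If $A$ preserves a line and some element of $A$ translates it non-trivially, then $A\leq M$ for some $M$, and the line is $\ell_M$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $O(1)$ for quantities bounded in terms of $\delta$.

(1) Let $\gamma$ be a geodesic of $X^*$ representing a segment in the interior of $I$. By thinness of quadrilaterals, each $a\in A$ acts on $\gamma$, up to an error $O(1)$, as a translation by some $t(a)$ with $t(a)/\lambda$ infinitesimal. There is $\kappa=O(1)$ such that commutators have $|t|\leq\kappa$, and such that an element with $|t|>\kappa$ is loxodromic with axis passing $O(1)$-close to $\gamma$. Acylindricity bounds the number of elements with $|t|\leq\kappa$, and we take $C$ to exceed this bound.

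So $A$ contains a loxodromic element $a$ whose axis follows $\gamma$. For $b\in A$, two of the commutators $[a^i,b]$ coincide. Thus $b$ centralizes a power of $a$ and lies in $M^+$, where $M=M(a)$. As $\gamma$ was arbitrary, $I\subset\ell_M$. The element $a^{C!}\in Z_M$ has translation length infinitesimal compared to $\lambda$, so its powers with exponents in $\Z^*$ realize all translations of $\ell_M$.

(2) An element $a$ which translates the line is loxodromic, and the line is $\ell_M$ for $M=M(a)$. The same commutator argument, on a long segment of the line, shows that the orientation-preserving elements of $A$ lie in $M$. The other elements conjugate $a$ into $M$, so they lie in $M$ by (L2).
\end{proof}

\begin{cor}\label{stable}
In any subgroup of $U_0$, the pointwise stabilizer of a tripod has order at most $C$, and an arc whose stabilizer has order greater than $C$ has the same stabilizer as each of its non-degenerate subarcs.

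If $x,y\in X^*$ are an infinite distance apart, and every element of $A\leq U$ moves both by finite amounts, then $A$ is lineal or has order at most $C$.
\end{cor}

\begin{proof}
An infinite lineal group lies in a unique $M$, and an element of $M^+$ fixing a point of $\ell_M$ fixes all of $\ell_M$. This gives the first two statements. For the last, take $o=x$ and $\lambda=d(x,y)$.
\end{proof}

\begin{dfn}
Let $H$ have a finite generating set $S_H$, and put $W=S_H\cup S_H\cdot S_H$. The \emph{energy} of a morphism $\ph:H\to U$ is
\[e(\ph)=\sum_{w\in W}\|\ph(w)\|\in\N^*.\]
If $\ph(H)$ is unbounded, then $\lambda=\min_x\max_{s\in S_H}d(x,\ph(s)x)$ is infinite. Taking $o$ to realize the minimum, we get an action of $H$ on $\widehat T$ with no global fixed point. The \emph{limit tree} $T_\ph$ is its minimal subtree.
\end{dfn}

By Serre's lemma, an action of $H$ on an $\R$-tree has a fixed point if every element of $W$ is elliptic. Consequently $\ph(H)$ is bounded if and only if $e(\ph)$ is finite.

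Corollary \ref{stable} allows us to use the following case of Guirardel's structure theorem.

\begin{thm}[{\cite[Theorem 5.1]{Gui08}}]\label{rips}
Let a finitely generated group $H$ act minimally and non-trivially on an $\R$-tree $T$, with stabilizers of tripods and of unstable arcs of order at most $C$. Let $\cH_0$ be a finite family of elliptic subgroups, and suppose that $H$ does not split relative to $\cH_0$ over a subgroup of order at most $C$. Then $T$ is a graph of actions in which each non-degenerate vertex action is
\begin{itemize}
\item simplicial; or
\item \emph{axial}: an action on a line with finitely generated image and dense orbits; or
\item of \emph{Seifert type}: modulo its kernel, dual to an arational measured foliation on a compact $2$-orbifold.
\end{itemize}
\end{thm}

In a Seifert type action every arc stabilizer equals the kernel. When the kernel is finite, each point stabilizer is finite or lies in a \emph{boundary subgroup}, the preimage of the group of a boundary component.

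\begin{lem}\label{seifert}
Let the action of $Q$ on $Y$ be of Seifert type with finite kernel $N$. There are automorphisms $\beta_k$ of $Q$ and points $y_k\in Y$ such that $d(y_k,\beta_k(g)y_k)\to0$ for every $g\in Q$, and such that $\beta_k$ agrees on each point stabilizer with conjugation by an element of $Q$.
\end{lem}

\begin{proof}
There are automorphisms of $Q/N$, induced by homeomorphisms of the orbifold, which have the first property; see \cite[Proposition 5.2]{RS94}, and \cite[\S4]{RW19} for orbifolds. There are finitely many extensions of $Q/N$ by $N$. There are also finitely many conjugacy classes of finite subgroups and boundary subgroups of $Q$, and each of these groups has finite outer automorphism group. So the mapping classes which lift to automorphisms of $Q$ with the second property form a subgroup of finite index. Pass to a subsequence lying in one coset, and precompose with a fixed automorphism.
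\end{proof}

We now define the hierarchies that we will construct.

\begin{dfn}
A finitely generated subgroup $H\leq U$ has \emph{height $0$} if it is bounded or lineal. It has \emph{height at most $h+1$} if it has a finite graph of groups decomposition in which the members of $\cH(H)$ are elliptic, the edge groups are finitely generated members of $\cA$, and the vertex groups have height at most $h$. It is \emph{constructible} if it has finite height.
\end{dfn}

\begin{lem}\label{hered}
Let $H$ be constructible.
\begin{enumerate}
\item[(1)] Every finitely generated subgroup of $H$ is constructible.
\item[(2)] Every lineal subgroup of $H$ is finitely generated.
\item[(3)] If $\pi:F\to H$ is an epimorphism from a finitely generated free group, then there are finitely generated subgroups $K_1,\ldots,K_r\leq F$ with bounded images such that $\ker\pi$ is normally generated by a finite set together with the groups $K_j\cap\ker\pi$.
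\end{enumerate}
\end{lem}

\begin{proof}
We use induction on the height.

(1) A finitely generated subgroup acts cocompactly on a subtree of the Bass--Serre tree. Its edge stabilizers are subgroups of finitely generated virtually abelian groups. So they are finitely generated, and hence so are its vertex stabilizers.

(2) It suffices to treat an infinite group $A=H\cap M$. The case where $H$ is lineal is clear. Stable translation lengths of loxodromic elements of $\Gamma$ have a positive lower bound \cite[Lemma 2.2]{Bow08}. So the elements $z\in Z_M$ with $\|z\|$ finite form a cyclic group, which settles the case where $H$ is bounded.

For the inductive step let $A$ act on the Bass--Serre tree. If it fixes a vertex, we use induction. If it contains a hyperbolic element, then it preserves a line, with kernel contained in an edge group, and so it is finitely generated.

Otherwise $A$ fixes an end and consists of elliptic elements. A non-trivial $z\in A\cap Z_M$ fixes a ray towards that end. The edge groups along the ray belong to $\cA$ and contain $z$, so they lie in $M$. Some $h\in H$ takes one edge of the ray to another, and $h\in A$ by (L2). This is impossible for an elliptic element fixing the end.

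(3) Edge groups are finitely generated, and finitely generated lineal groups are finitely presented. By induction, $H$ is the quotient by finitely many relations of the free product of a finitely generated free group and finitely many bounded subgroups. Take the $K_j$ to be generated by lifts of finite generating sets of these subgroups.
\end{proof}

\begin{rmk}\label{glue}
We will modify morphisms one vertex at a time. Let $H$ be the fundamental group of a graph of groups with a vertex group $A$, let $\ph:H\to U$ be a morphism, and let $\theta:A\to U$ agree with $\ph$ up to conjugacy on each incident edge group. Conjugating along a maximal subtree and adjusting the stable letters gives a morphism $H\to U$ which is conjugate to $\theta$ on $A$ and to $\ph$ on each of the other vertex groups.
\end{rmk}

\section{JSJ decompositions and shortening}\label{secshort}

Throughout this section $H\leq U$ is finitely generated and is neither bounded nor lineal. We write $\cH=\cH(H)$, and assume that $H$ does not split over a subgroup of order at most $C$ relative to some finite family $\cH_0\subseteq\cH$.

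\subsection{The JSJ splitting}

Let $\cT$ be the family of limit trees $T_\ph$, where $\ph:H\to U$ is injective, is inner on each member of $\cH$, and has unbounded image. Let $\cH'$ be the family of subgroups of $H$ which fix a point in every tree of $\cT$. The elements of a bounded group are elliptic in every limit tree, so $\cH\subseteq\cH'$.

\begin{lem}\label{pullback}
Let $\ph$ be as above and let $A\leq H$. If $\ph(A)$ is infinite and lineal, then $A$ is lineal. In particular, arc stabilizers of order greater than $C$ in trees of $\cT$ are lineal.
\end{lem}

\begin{proof}
Choose $a\in A$ with $1\neq\ph(a)\in Z_M$, where $\ph(A)\leq M$. If $a$ were not loxodromic then $\langle a\rangle\in\cH$, and $\ph(a)$ would be conjugate to $a$, which is absurd. Since $A$ normalizes $\langle a\rangle$, it lies in $M(a)$.
\end{proof}

An \emph{$(\cA,\cH')$-tree} is a minimal simplicial $H$-tree without inversions, with edge stabilizers in $\cA$, in which the members of $\cH'$ are elliptic. Its edge stabilizers have order greater than $C$, by our assumption on $H$. A subgroup is \emph{universally elliptic} if it fixes a point in every such tree. A tree is \emph{$(2,C)$-acylindrical} if the stabilizer of every segment with three edges has order at most $C$. One tree \emph{dominates} another if there is an equivariant map from the first to the second.

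The next construction is a collapsed tree of cylinders in the sense of \cite[\S7]{GL17}.

\begin{lem}\label{cylinders}
Every $(\cA,\cH')$-tree $\Theta$ dominates a $(2,C)$-acylindrical $(\cA,\cH')$-tree $\Theta_c$ such that
\begin{enumerate}
\item[(1)] the edge stabilizers of $\Theta_c$ are elliptic in $\Theta$;
\item[(2)] each vertex stabilizer of $\Theta_c$ is a vertex stabilizer of $\Theta$, is lineal, or belongs to $\cH'$; and
\item[(3)] no edge of $\Theta_c$ has two endpoints with lineal stabilizer, and an edge whose stabilizer is not virtually cyclic has one such endpoint.
\end{enumerate}
\end{lem}

\begin{proof}
We define an equivalence relation on the subgroups $D\leq H$ with $D\in\cA$ and $|D|>C$. Two lineal ones are equivalent if they lie in the same $M$. The stabilizer of such a class is $H\cap M$.

If $D$ is not lineal, then it is finite or belongs to $\cH$. It therefore fixes a point $x_T(D)$ in each $T\in\cT$, and this point is unique by Lemma \ref{pullback}. Two non-lineal groups are equivalent if they fix the same point in every $T\in\cT$. The stabilizer of such a class is the intersection $R_D$ of the stabilizers of the points $x_T(D)$, and $R_D\in\cH'$.

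Nested groups are equivalent. Inequivalent groups share at most $C$ elements. Indeed, for two lineal groups this is (L2). In the other cases the intersection is lineal or fixes an arc in some $T\in\cT$. If its order exceeded $C$ it would contain a loxodromic element, and both groups would be lineal.

If $\Theta$ is a point, let $\Theta_c=\Theta$. Otherwise, a \emph{cylinder} is the union of the edges of $\Theta$ whose stabilizers lie in one class. Cylinders are connected. In the non-lineal case $R_D$ fixes a point, and the path to it from an edge $e$ of the cylinder is fixed by $H_e$. In the lineal case, given edges $e,e'$ of the cylinder, take non-trivial $z\in H_e\cap Z_M$ and $z'\in H_{e'}\cap Z_M$. They commute, so they have a common fixed point, and each edge on the paths from $e$ and $e'$ to that point is fixed by $z$ or $z'$.

Form the bipartite tree whose vertices are the cylinders $Y$ and the vertices $v$ lying in at least two cylinders, with an edge $(v,Y)$ whenever $v\in Y$. The groups $H_v$ occurring here are not lineal, as they contain inequivalent edge groups. The stabilizer of $(v,Y)$ is $H_v\cap H_Y$. If $Y$ is of lineal type, this group belongs to $\cA$.

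If not, then $H_Y=R_D$ fixes a vertex $y\in Y$. For $v\neq y$, the group $H_v\cap H_Y$ is the stabilizer of the first edge of $[v,y]$, so it belongs to $\cA$. Thus at most one edge at $Y$ has its stabilizer outside $\cA$, and that stabilizer is $H_Y$. Collapse all these exceptional edges to get $\Theta_c$. The collapse only absorbs vertices $Y$ into adjacent vertices $y$ with $H_Y\leq H_y$.

Domination and (1)--(3) follow from this description. The stabilizer of an uncollapsed edge $(v,Y)$ is in the class defining $Y$. A segment with three edges involves two different cylinders, so its stabilizer has order at most $C$.
\end{proof}

A subgroup is \emph{small} if it fixes a point or an end, or preserves a line, in every $(\cA,\cH')$-tree. Virtually abelian groups are small. By Lemma \ref{cylinders}, the tree $\Theta$ \emph{smally dominates} $\Theta_c$: it dominates $\Theta_c$, the edge stabilizers of $\Theta_c$ are elliptic in $\Theta$, and subgroups elliptic in $\Theta_c$ but not in $\Theta$ are small. We can therefore apply the following case of a theorem of Guirardel and Levitt.

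\begin{thm}[{\cite[\S8.2]{GL17}}]\label{jsj}
Let $H$ be finitely generated and let $\cH'$ be any family of subgroups. Let $\cA$ be a family of small subgroups which is closed under conjugation and passing to subgroups, and which contains all finite and virtually cyclic subgroups. Suppose that every $(\cA,\cH')$-tree smally dominates a $(2,C)$-acylindrical one. Then there is a JSJ tree $J$ over $\cA$ relative to $\cH'$, and each vertex stabilizer of $J$ is universally elliptic, small, or QH with finite fiber.
\end{thm}

A QH vertex group $Q$ with finite fiber maps onto the fundamental group of a compact hyperbolic $2$-orbifold with finite kernel. Its intersection with each member of $\cH'$ is finite or lies in a boundary subgroup.

Suppose that a small subgroup $V$ is not elliptic in some $(\cA,\cH')$-tree $\Theta$. We claim that $V$ is lineal. If $V$ is elliptic in $\Theta_c$, this follows from Lemma \ref{cylinders}(2). If not, smallness and acylindricity force $V$ to be infinite and virtually cyclic. It is not in $\cH$, so again it is lineal.

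\begin{dfn}
Let $\Delta$ be the graph of groups $J_c/H$. A vertex group of $\Delta$ which is not lineal is called \emph{rigid} if it is universally elliptic. Otherwise, by the above, it is QH with finite fiber, and we call it \emph{flexible}.
\end{dfn}

Lineal subgroups of flexible vertex groups are virtually cyclic. So by Lemma \ref{cylinders}(3), \emph{every edge of $\Delta$ whose group is not virtually cyclic joins a lineal vertex to a rigid one}.

\subsection{Deformations}

Fix a finite set $\cF$ of finite subgroups of $H$. Let $\cR$ be the finite list consisting of the members of $\cF$, the rigid vertex groups of $\Delta$, and representatives of the non-lineal boundary subgroups of the flexible vertex groups. These boundary subgroups belong to $\cH$, so every member of $\cR$ is universally elliptic. Conversely, a member of $\cH$ is elliptic in $\Delta$ and is not lineal, so it is conjugate into a member of $\cR$.

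\begin{dfn}
Let $\cD$ be the set of morphisms $H\to U$ which are inner on every member of $\cR$.
\end{dfn}

The set $\cD$ contains the inclusion, and its members are inner on every member of $\cH$. The following lemma replaces the usual approximation of $H$ by finitely presented groups.

\begin{lem}\label{internal}
The set $\{\ph|_{S_H}:\ph\in\cD\}\subseteq U^{S_H}$ is internal.
\end{lem}

\begin{proof}
We describe $\cD$ by finitely many equations with coefficients in $U$, using the presentation of $H$ given by $\Delta$ and a maximal subtree.

Let $A\leq M$ be a lineal vertex group, and let $A_1,\ldots,A_m\leq A$ be the groups of the edges joining it to rigid vertices. Since $H$ is finitely generated, $A$ is finitely generated relative to its incident edge groups. The other incident edge groups are virtually cyclic, so $A$ is generated by $A_1,\ldots,A_m$ and a finite set $Y_A$.

Take as unknowns a conjugating element for each member of $\cR$, together with the images of the stable letters, of the sets $Y_A$, and of finite generating sets of the flexible vertex groups. The edge relations prescribe $\ph$ on $A_j$ to be conjugation by an element $g_j$, which is a word in the unknowns and constants.

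Finitely many equations express the relations of the flexible vertex groups, the remaining edge relations, and the conditions on those members of $\cR$ which are not rigid vertex groups. It remains to express the relations of each $A$. If $m=0$, then $A$ is finitely presented.

If $m\geq1$, choose non-trivial $z_j\in A_j\cap Z_M$. First impose the finitely many relations of $A$ of the form
\[yz_1y^{-1}=z_1^{\pm1}\quad(y\in Y_A),\qquad [z_1,z_j]=1.\]
By (L2), these force the elements $g_1^{-1}\ph(y)g_1$ and $g_1^{-1}g_j$ to lie in $M$. All the relations of $A$ are equations in these finitely many elements, with coefficients in $M$. By Lemma \ref{noetherian}, finitely many of them imply the rest.
\end{proof}

\begin{thm}[Shortening argument]\label{shortening}
Some $\ph\in\cD$ is non-injective or has bounded image.
\end{thm}

\begin{proof}
Suppose not. By Lemma \ref{internal} there is $\ph\in\cD$ of least energy. Its limit tree $T$ belongs to $\cT$, and Theorem \ref{rips} applies to it. We cut the simplicial vertex trees into their edges, subdividing to avoid inversions. Let $\Theta$ be the skeleton of the resulting graph of actions. This is the bipartite tree which joins each non-degenerate vertex tree to those of its points that lie in another vertex tree. It is minimal \cite[\S1]{Gui08}.

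Axial vertex groups are lineal by Lemmas \ref{arcs}(2) and \ref{pullback}. The kernel of a Seifert type action fixes a tripod, so it has order at most $C$. Hence the edge stabilizers of $\Theta$ are in $\cA$. A subgroup fixing a point of $T$ is elliptic in $\Theta$, so $\Theta$ is an $(\cA,\cH')$-tree.

\medskip\noindent\emph{Step 1: every $K\in\cR$ fixes a point of $T$.}
The group $K$ is universally elliptic, so it fixes a vertex of $\Theta$. We may assume that it preserves an axial or Seifert type tree $Y$ and has no fixed point there.

In the axial case $K$ contains a non-trivial translation. The vertex group has an action on a simplicial line, through $\Z$ or $D_\infty$, in which this element is hyperbolic. In the Seifert case $K$ contains an element of infinite order lying in no boundary subgroup. That element is hyperbolic in $Y$, and hence in the splitting dual to a multicurve approximating the foliation.

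In both cases the point stabilizers of $Y$ are elliptic in the new splitting of the vertex group. Refining $\Theta$ by it gives an $(\cA,\cH')$-tree in which $K$ is not elliptic, a contradiction.

It follows that \emph{any morphism $H\to U$ which is conjugate to $\ph$ on each point stabilizer of $T$ belongs to $\cD$}.

\medskip\noindent\emph{Step 2: there is no axial vertex.}
Let $A$ be an axial vertex group, so that $\ph(A)\leq M$ and the vertex tree is $\ell_M$. The translations in the image of $A$ form a group $\Lambda\cong\Z^r$ with $r\geq2$. Choose an origin in $\ell_M$, at the center of a reflection of $A$ if there is one. Then $a\in A$ acts by $x\mapsto\pm x+\tau(a)$ with $\tau(a)\in\Lambda$. For any morphism $\mu:\Lambda\to Z_M$, put
\[\theta(a)=\mu(\tau(a))^2\,\ph(a).\]
By (L1), this is a morphism $A\to M$.

Let $D\leq A$ fix a point. Its orientation-preserving elements have $\tau=0$, and its reflections all have the same value $v$ of $\tau$. So on $D$ the morphism $\theta$ is $\ph$ followed by conjugation by $\mu(v)$, where we take $v=0$ if there are no reflections. By Remark \ref{glue}, $\theta$ gives a member of $\cD$.

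Choose $a_1,a_2\in A$ acting as the first two vectors of a basis of $\Lambda$. Put $q=[M:Z_M]$ and $b_i=a_i^q$. Then $\langle b_1,b_2\rangle\cong\Z^2$. In $Z_M\cong\Z^*$, written additively,
\[\theta(b_i)=\ph(b_i)+2q\,\mu(\tau(a_i)).\]
We can choose $\mu$ so that both $\theta(b_1)$ and $\theta(b_2)$ are standard integers. Then $\theta$ is not injective, contrary to our assumption on $\cD$.

\medskip\noindent\emph{Step 3: there is no Seifert type vertex.}
Let $Q$ act on a Seifert type vertex tree $Y$, and take $\beta_k$ and $y_k$ from Lemma \ref{seifert}. For an edge $e$ of $\Theta/H$ at $Q$, let $p_e\in Y$ be its attaching point, and let $\beta_k$ agree on $H_e$ with conjugation by $\gamma_{e,k}\in Q$. Since $|H_e|>C$, some $b\in H_e$ lies outside the kernel, and so fixes only the point $p_e$ of $Y$. Therefore
\[d(y_k,\gamma_{e,k}\,p_e)=\tfrac12\, d(y_k,\beta_k(b)y_k)\longrightarrow0.\]
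Extend $\beta_k$ to an automorphism $\alpha_k$ of $H$ in the usual way. In a loop in the graph of groups, each letter $g\in Q$ lying between edges $e$ and $e'$ is replaced by $\gamma_{e,k}^{-1}\beta_k(g)\gamma_{e',k}$, and all other letters are unchanged. The automorphism $\alpha_k$ is a conjugation on each point stabilizer of $T$, so $\ph\circ\alpha_k\in\cD$.

Represent the conjugacy class of $w\in W$ by a cyclically reduced loop. Its translation length in $T$ is a sum of contributions from its letters, and a letter $g\in Q$ between $e$ and $e'$ contributes $d(p_e,gp_{e'})$. After applying $\alpha_k$, this contribution becomes
\[d\big(\gamma_{e,k}\,p_e,\ \beta_k(g)\gamma_{e',k}\,p_{e'}\big),\]
which tends to $0$. The other contributions do not change. If $w$ is conjugate into $Q$, its whole translation length tends to $0$.

The total contribution of $Q$ to the elements of $W$ is positive. Otherwise, by Serre's lemma, $H$ would fix a point in the tree obtained by collapsing all vertex trees outside the orbit of $Y$, and that tree is minimal and non-degenerate. So $e(\ph\circ\alpha_k)<e(\ph)$ for large $k$, a contradiction.

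\medskip\noindent\emph{Step 4: $T$ is not simplicial.}
Suppose that it is, and let $[p,q]$ be an edge with stabilizer $D$. Then $|D|>C$. By Lemma \ref{arcs}(1) there is $z\in U_0$ which centralizes $\ph(D)$ and satisfies $zq=p$ in $\widehat T$.

Remove from $T$ the interiors of the edges in the orbit of $[p,q]$. Let $T_1\ni p$ and $T_2\ni q$ be the resulting components, with stabilizers $H_1$ and $H_2$. If $H=H_1*_DH_2$, define $\ph'$ to be $\ph$ on $H_1$, and $\ph$ followed by conjugation by $z$ on $H_2$. If instead $H=H_1*_D$, with stable letter $t$ such that $T_2=tT_1$, define $\ph'$ to be $\ph$ on $H_1$ and put $\ph'(t)=z\ph(t)$. In either case $\ph'\in\cD$.

Let $T'$ be obtained from $T$ by collapsing the orbit of $[p,q]$. Because $zq=p$, the inclusion of $T_1$ and the map $x\mapsto zx$ on $T_2$ extend to a $\ph'$-equivariant $1$-Lipschitz map $T'\to\widehat T$. So the translation length of $\ph'(w)$ in $\widehat T$ is at most that of $w$ in $T'$. By Serre's lemma again, the axis of some $w\in W$ crosses an edge in the orbit of $[p,q]$. Hence $e(\ph')<e(\ph)$, the final contradiction.
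\end{proof}

\section{Applications of the shortening argument}

\subsection{Finite hierarchies}\label{sechier}

\begin{lem}\label{qh}
The flexible vertex groups of $\Delta$ are constructible.
\end{lem}

\begin{proof}
Let $Q$ be such a group, with orbifold $O$. Every member of $\cH(Q)$ lies in a non-lineal boundary subgroup.

Suppose first that some component $\partial$ of $\partial O$ has a lineal boundary subgroup. Cut $O$ along a maximal system of disjoint, non-parallel essential arcs based on $\partial$. This splits $Q$ over finite groups, relative to the other boundary subgroups, with each vertex group finite or one of those boundary subgroups. These vertex groups have height $0$, so $Q$ is constructible.

Otherwise all boundary subgroups belong to $\cH$. As $Q$ is not universally elliptic, it splits over a virtually cyclic group relative to its boundary subgroups. So $O$ contains an essential simple closed geodesic \cite[\S5.1]{GL17}. The edge group of the dual splitting is infinite, virtually cyclic, and contained in no boundary subgroup, so it is lineal. Each vertex group of this splitting is therefore virtually cyclic or is covered by the first case.
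\end{proof}

\begin{lem}\label{linnell}
Every finitely generated $H\leq U$ has a finite graph of groups decomposition relative to $\cH(H)$, with edge groups of order at most $C$, in which each vertex group $H_v$ does not split over a group of order at most $C$ relative to some finite subset of $\cH(H_v)$.
\end{lem}

\begin{proof}
We consider only splittings over groups of order at most $C$. Linnell's accessibility theorem bounds the number of edges in such a splitting, provided that it is minimal and has no redundant vertex \cite{Lin83,Wei12}. So for each finite $\cH_0\subseteq\cH(H)$ there is a splitting relative to $\cH_0$ whose vertex groups do not split further relative to $\cH_0$. It dominates all other splittings relative to $\cH_0$.

Enlarging $\cH_0$ gives a dominated splitting. Suppose that the domination is strict $m$ times in succession. Since finite groups are elliptic in every tree, we can then refine the last splitting $m$ times, and obtain one with at least $m$ edges. So $m$ is bounded, and for some $\cH_0$ no enlargement changes the elliptic subgroups. The corresponding splitting is relative to $\cH(H)$.

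Finally, each member of $\cH_0$ is infinite and so fixes a unique vertex. Its conjugates contained in $H_v$ therefore form at most one $H_v$-conjugacy class.
\end{proof}

\begin{lem}\label{step}
Let $H\leq U$ be finitely generated. Suppose that $\psi(H)$ is constructible for every non-injective $\psi:H\to U$ which is inner on each member of $\cH(H)$. Then $H$ is constructible.
\end{lem}

\begin{proof}
It suffices to show that each vertex group $H_v$ of Lemma \ref{linnell} is constructible, and we may assume that $H_v$ is neither bounded nor lineal. Apply \S\ref{secshort} to $H_v$, taking $\cF$ to be the set of incident edge groups. We get a splitting $\Delta$ and, by Theorem \ref{shortening}, a morphism $\ph\in\cD$ which is non-injective or has bounded image.

In both cases $\ph(H_v)$ is constructible. This is clear if it is bounded. If $\ph$ is not injective, Remark \ref{glue} gives a non-injective $\psi:H\to U$ which is conjugate to $\ph$ on $H_v$ and is inner on the other vertex groups. Then $\psi$ is inner on each member of $\cH(H)$, so $\psi(H)$ is constructible, and Lemma \ref{hered}(1) applies.

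Each rigid vertex group of $\Delta$ is conjugate in $U$ to a subgroup of $\ph(H_v)$. By Lemma \ref{hered}(2), its lineal subgroups are finitely generated. So all edge groups of $\Delta$ are finitely generated, and hence so are all vertex groups. Now the rigid vertex groups are constructible by Lemma \ref{hered}(1), the flexible ones are constructible by Lemma \ref{qh}, and the lineal ones have height $0$.
\end{proof}

A descending chain of $\Gamma$-limit groups need not terminate. The proof below uses only chains in which the bounded subgroups are preserved. It adapts Sela's proof of the descending chain condition; compare \cite{Sel09,JS10,GH19}.

\begin{thm}\label{hierarchy}
Let $\Gamma$ act acylindrically on a connected hyperbolic graph. Then every finitely generated subgroup of $\Gamma^*$ is constructible.
\end{thm}

\begin{proof}
Let $F$ be a finitely generated free group, and call $\ph:F\to U$ \emph{bad} if its image is not constructible. Write $\ph\prec\psi$ if $\ker\ph\subsetneq\ker\psi$ and $\psi|_K$ is conjugate to $\ph|_K$ for every finitely generated $K\leq F$ with $\ph(K)\in\cH(U)$. This relation is transitive. By Lemma \ref{step}, for every bad $\ph$ there is a bad $\psi\succ\ph$.

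We claim that every sequence $\ph_0\prec\ph_1\prec\cdots$ has a bad upper bound. Consider the following countably many internal conditions on a morphism $\psi:F\to U$:
\[\psi(w)=1,\qquad\|\psi(w)\|\leq m,\qquad\psi|_K\text{ is conjugate to }\ph_j|_K.\]
Here $w\in F$, $m,j\in\N$, and $K\leq F$ is finitely generated. By saturation there is $\psi$ which satisfies each of these conditions exactly when $\omega$-almost every $\ph_i$ does. Then $\ker\psi=\bigcup_i\ker\ph_i$, and $\ph_i\prec\psi$ for all $i$. Moreover, boundedness is detected by the energy, so if $\psi(K)$ is bounded then so is some $\ph_i(K)$.

Suppose that $\psi$ is not bad, and let $K_1,\ldots,K_r$ be given by Lemma \ref{hered}(3). Fix $j$, and choose $i$ with $\ph_i(K_j)$ bounded. If $\ph_i(K_j)\in\cH(U)$, then $K_j\cap\ker\psi=K_j\cap\ker\ph_i$. If not, then $\ph_i(K_j)$ is finite or lineal. Its quotient $\psi(K_j)$ is then finitely presented, and $K_j\cap\ker\psi$ is the normal closure in $K_j$ of a finite set.

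In both cases $K_j\cap\ker\psi\leq\ker\ph_i$ for large $i$. It follows that $\ker\psi=\ker\ph_i$ for large $i$, which is a contradiction. This proves the claim.

If a bad morphism existed, transfinite recursion would now give a $\prec$-increasing chain of bad morphisms indexed by all the countable ordinals. Their kernels would form an uncountable, well-ordered, strictly increasing chain of subsets of the countable set $F$. This is impossible.
\end{proof}

\subsection{Envelopes}\label{secenv}

From now on $\Gamma=\langle S\rangle$ is hyperbolic relative to $P_1,\ldots,P_n$, and $X$ is its relative Cayley graph. We need two more facts.

\begin{itemize}
\item[(R4)] There is a constant $c$ with the following property. Suppose that a cycle of length $m$ in $X$ has an edge labelled $p\in P_i$ which is \emph{isolated}, meaning that no other $P_i$-edge of the cycle lies in the same coset of $P_i$. Then $p$ has length at most $cm$ in a fixed finite generating set of $P_i$ \cite[Lemma 2.27, Proposition 2.29]{Osi06a}.
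\item[(R5)] Let $N_1$ be a peripheral subgroup of a finitely generated relatively hyperbolic group $L_1$, and let $N\geq N_1$ be finitely generated. Then $L_1*_{N_1}N$ is relatively hyperbolic, with $N$ replacing $N_1$. If $N_1$ is embedded in a peripheral subgroup of a second relatively hyperbolic group, or in a different peripheral subgroup of $L_1$, then the resulting amalgam or HNN extension is hyperbolic relative to the peripheral subgroups other than $N_1$ \cite[Theorem 0.1]{Dah03}. Amalgams and HNN extensions over finite groups are hyperbolic relative to the peripheral subgroups of the vertex groups.
\end{itemize}

Let $B\leq U$ be the subgroup of elements at finite distance from $1\in X^*$. By \L o\'s's theorem it is generated by $\Gamma$ and the $P_i^*$. Since $U$ is transitive on the vertices of $X^*$, every bounded subgroup is conjugate into $B$.

\begin{lem}[{Compare \cite[\S7]{GH19}}]\label{bounded}
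The group $B$ is obtained from $\Gamma$ by amalgamating each $P_i^*$ along $P_i$. An infinite subgroup of $B$ contained in a cusp is conjugate in $B$ into some $P_i^*$.
\end{lem}

\begin{proof}
Suppose that a reduced word $\gamma_0p_1\gamma_1\cdots p_m\gamma_m$ is trivial in $U$, where $m\geq1$, $\gamma_j\in\Gamma$ and $p_j\in P_{i_j}^*\setminus P_{i_j}$. Write the $\gamma_j$ as words in $S$. In $\omega$-almost every coordinate we get a cycle in $X$ of fixed length, while the lengths of the coordinates of each $p_j$ tend to infinity along $\omega$. By (R4), no edge $p_j$ is isolated.

Choose $j<k$ with $p_j$ and $p_k$ in the same coset and $k-j$ minimal. If $k=j+1$, then $i_j=i_k$ and $\gamma_j\in P_{i_j}$, so the word is not reduced. Otherwise, close up the subpath between $p_j$ and $p_k$ with one edge of their coset. In this cycle $p_{j+1}$ is isolated, contradicting (R4).

Now let $K\leq B\cap uP_i^*u^{-1}$ be infinite. It is not lineal, by (L3), and its elements move both $1$ and $u$ by finite amounts. By Corollary \ref{stable}, $u\in B$.
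\end{proof}

\begin{proof}[Proof of Proposition \ref{envelope}]
Let $H\leq U$ be finitely generated. By Theorem \ref{hierarchy} we may use induction on its height. If $H$ is lineal or finite, take $L=H$, with $\cN=\{H\}$ when $H$ is infinite.

If $H$ is bounded, then after conjugation it lies in $L=\langle\Gamma,P_1',\ldots,P_n'\rangle$ for some finitely generated groups $P_i\leq P_i'\leq P_i^*$. By Lemma \ref{bounded}, $L$ is obtained from $\Gamma$ by amalgamating the $P_i'$. So it is hyperbolic relative to them, by (R5). Let $\rho$ be the inclusion. For (c), note that $B$ is obtained from $L$ by amalgamating each $P_i^*$ along $P_i'$. An element of $L$ which is conjugate in $B$ into $P_i^*$ fixes an edge at the vertex $L$ of the Bass--Serre tree, so it is parabolic in $L$.

For the inductive step we add one edge of the splitting at a time. So assume that $H=H_1*_DH_2$, or that $H=H_1*_D$ with stable letter $t$ and associated subgroups $D$ and $D'=tDt^{-1}$. Here $D\in\cA$ is finitely generated, the members of $\cH(H)$ are elliptic, and $H_i$ has an envelope $(L_i,\cN_i,\rho_i)$. If $D$ is finite, let $L$ be the corresponding amalgam or HNN extension of the $L_i$.

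Suppose that $D$ is infinite, and let $E$ be the member of $\cE$ containing it. By (R1), each copy of $D$ is parabolic in $L_i$ or is virtually cyclic and loxodromic. In the latter case we add the maximal virtually cyclic subgroup containing it to $\cN_i$, using (R2). This preserves (b): the kernel of $\rho_i$ on that subgroup is finite, hence trivial by (a), and the image is infinite and virtually cyclic. So we may assume that the two copies of $D$ lie in maximal parabolic subgroups $N_1$ and $N_2$. There are three cases, and in each we define a finitely generated group $N\leq E$.

\begin{itemize}
\item In the amalgam case, $\rho_i(N_i)\leq E$ by (L3). Put
\[N=\langle\rho_1(N_1),\rho_2(N_2)\rangle,\qquad L=L_1*_{N_1}N*_{N_2}L_2.\]

\item In the HNN case, say $D\leq N_1$ and $D'\leq N_2$. If $N_1$ and $N_2$ are not conjugate in $L_1$, put
\[N=\langle\rho_1(N_1),\ t^{-1}\rho_1(N_2)t\rangle.\]
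Let $L$ be the HNN extension of $L_1*_{N_1}N$ in which a stable letter $s$ satisfies $s^{-1}xs=t^{-1}\rho_1(x)t\in N$ for $x\in N_2$. Send $t\in H$ to $s$, and put $\rho(s)=t$.

\item If instead $N_2=lN_1l^{-1}$ with $l\in L_1$, then $t'=\rho_1(l)^{-1}t$ conjugates $D$ into $E$. So $t'\in E$ by (L3). Put
\[N=\langle\rho_1(N_1),t'\rangle,\qquad L=L_1*_{N_1}N,\]
and send $t\in H$ to $lt'\in L$.
\end{itemize}

In each case the edge relations of $H$ hold in $L$. The maps $\rho_i$ and the inclusion of $N$ define $\rho:L\to U$, and the composite $H\to L\to U$ is the inclusion. So $H$ embeds in $L$. By (R5), $L$ is relatively hyperbolic, with $N$ replacing $N_1$ and $N_2$, and (b) holds.

Whether $D$ is finite or infinite, every finite subgroup of $L$ is conjugate into some $L_i$ or into $N$, which gives (a). An element of $H$ of infinite order lying in a cusp generates a member of $\cH(H)$. It is therefore conjugate into some $H_i$, which gives (c).
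\end{proof}

\section{Quasiconvexity from algebraic closure}\label{secqc}

If $\Gamma$ is not finitely presented, an algebraically closed subgroup $G$ need not be a retract, and we have only the morphism $\Gamma\to G^*$ of Lemma \ref{retraction}. We use the hierarchy of its image to project back to $G$. For a generating set $\Sigma$, possibly infinite, we write $|\cdot|_\Sigma$ for word length.

\begin{lem}\label{project}
Let $H$ act on a simplicial tree without inversions, and let $v$ be a vertex. Suppose that $H$ is generated by the union $\Sigma$ of a finite set and finitely many elliptic subgroups. Then there are a constant $c$ and a set $\Sigma_v\subseteq H_v$ such that every $h\in H_v$ is a product $h_1\cdots h_m$ of non-trivial elements of $\Sigma_v$ with
\[\sum_i|h_i|_\Sigma\leq c\,|h|_\Sigma.\]
The set $\Sigma_v$ is the union of a finite set, finitely many conjugates of the subgroups in $\Sigma$, and finitely many stabilizers of edges at $v$.
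\end{lem}

\begin{proof}
The group $H$ acts cocompactly on a subtree containing $v$ and a fixed vertex of each subgroup in $\Sigma$. View $H$ as the fundamental group of the quotient graph of groups, based at $v$. Write each of the finitely many generators as a loop. Write the elements of each subgroup in $\Sigma$ as loops $pkp^{-1}$, where $p$ is a fixed path and $k$ ranges over a fixed subgroup of a vertex group.

A $\Sigma$-word for $h$ then becomes a loop with proportionally many letters, and this lifts to a closed path at $v$ in the tree. Cut it at each visit to $v$. The pieces are letters lying in $H_v$, and subloops which leave and return along the same edge. Each such subloop represents an element of one of the finitely many edge groups incident to $v$. The $\Sigma$-length of each piece is at most a constant times its number of letters.
\end{proof}

A \emph{cusped generating set} of a finitely generated group $H\leq U$ is a generating set which is the union of a finite set and finitely many finitely generated subgroups, each contained in a cusp.

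\begin{lem}\label{undistorted}
Let $\Sigma$ be a cusped generating set of $H$, and let $D\leq H$ be lineal and finitely generated. Then word length in $D$ is at most a constant times $|\cdot|_\Sigma$.
\end{lem}

\begin{proof}
We may assume that $D$ is infinite. Take an envelope $(L,\cN,\rho)$ of $H$. As in \S\ref{secenv}, we may assume that $D\leq N\in\cN$. Then $\rho(N)$ is lineal, so $N$ is finitely generated and virtually abelian, and $D$ is undistorted in $N$.

Each infinite subgroup in $\Sigma$ is conjugate in $L$ into a member of $\cN$. That member maps into a cusp, so it is not $N$. Thus a $\Sigma$-word for $g\in D$ gives a path of proportional length, with no $N$-edges, in the relative Cayley graph of $L$. Close it up with the $N$-edge labelled $g$, and apply (R4).
\end{proof}

\begin{prop}\label{lipschitz}
Let $G\leq\Gamma$ be algebraically closed and contain a non-abelian free subgroup. Then $G$ is generated by the union $\Sigma$ of a finite set and finitely many parabolic subgroups, and there is a constant $c$ with $|g|_\Sigma\leq c\,|g|_S$ for all $g\in G$.
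\end{prop}

\begin{proof}
Let $r:\Gamma\to G^*$ be given by Lemma \ref{retraction}. Consider finitely generated groups $H$ with $G\leq H\leq G^*$ which have a cusped generating set $\Sigma$ such that $|\cdot|_\Sigma$ is at most a constant times $|\cdot|_S$ on $G$. The group $r(\Gamma)$, with generating set $r(S)$, is an example. By Theorem \ref{hierarchy} we may choose such an $H$ of least height.

Suppose that this height is positive, and consider the corresponding splitting. The subgroups in $\Sigma$ are finite or in $\cH(H)$, so they are elliptic. Every finitely generated subgroup of $G$ containing a non-abelian free group is in $\cH(H)$. It fixes a unique vertex, because edge groups are virtually abelian. Hence $G$ fixes a vertex $v$.

Apply Lemma \ref{project}. By (L3), each edge group in $\Sigma_v$ is finite, lineal, or contained in a cusp. Replace the infinite lineal ones by finite generating sets. By Lemma \ref{undistorted}, the resulting generating set $\Sigma'$ of $H_v$ is cusped, and $|\cdot|_{\Sigma'}$ is at most a constant times $|\cdot|_\Sigma$ on $H_v$. Since $H_v$ has smaller height, this contradicts the choice of $H$.

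So $H$ has height $0$. It is not lineal, so its elements move some point $x\in X^*$ by finite amounts. The elements of $G$ move both $x$ and $1$ by finite amounts, so $d(1,x)$ is finite by Corollary \ref{stable}. Thus $H\leq B$.

Let $H$ act on the Bass--Serre tree of the amalgam in Lemma \ref{bounded}, and let $v$ be the vertex with stabilizer $\Gamma$ in $B$. Then
\[G\leq H_v=H\cap\Gamma\leq G^*\cap\Gamma=G.\]
By Lemma \ref{bounded}, each infinite subgroup in $\Sigma$ fixes a vertex of some type $P_i^*$. So any conjugate of it contained in $G$ fixes an edge at $v$. Stabilizers of edges at $v$ are parabolic in $\Gamma$, and Lemma \ref{project} finishes the proof.
\end{proof}

Proposition \ref{lipschitz} compares relative length in $G$ with absolute length in $\Gamma$. This is weaker than undistortion, and it remains to see that it implies relative quasiconvexity. For the rest of the paper, $d_S$ is the word metric of $S$. All distances are measured in $d_S$, while paths, their lengths, and geodesics are taken in $X$. There are constants $\nu,\kappa\geq1$ with the following properties.

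\begin{itemize}
\item[(R6)] If a path of length $m\geq1$ has the same endpoints as a geodesic, then every vertex of the geodesic is within distance $\nu(1+\log_2m)$ of a vertex of the path. This follows by bisection from the corresponding statement for geodesic triangles \cite[Theorem 3.26]{Osi06a}.
\item[(R7)] Let $Y$ be a coset of some $P_i$, and let $\pi:\Gamma\to Y$ be a nearest-point projection. If $d_S(\pi x,\pi y)>\kappa$, then every geodesic from $x$ to $y$ has an edge with both endpoints in $Y$ \cite[Lemma 1.15]{Sis13}.
\end{itemize}

\begin{lem}\label{criterion}
Let $G\leq\Gamma$ and $c\geq1$. Suppose that any $g,g'\in G$ are joined by a path of length at most $c\,d_S(g,g')$ whose vertices are all within distance $c$ of $G$. Then $G$ is relatively quasiconvex.
\end{lem}

\begin{proof}
Fix an integer $\ell\geq16c\kappa$. Put $R_0=\nu(1+\log_2\ell)$ and $R=R_0+c$. Let $t\geq\max(R,\kappa)$.

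\medskip\noindent\emph{Claim.} Let $x,u$ be points of a peripheral coset $Y$, both within distance $t$ of $G$, with $d_S(x,u)>16t$. Then some $u'\in Y$ is within distance $R$ of $G$ and satisfies $d_S(x,u')\leq16t$.

\medskip
Put $m=d_S(x,u)$. It suffices to find $u'\in Y$ within distance $R$ of $G$ with $d_S(x,u')\leq m/2$, since we can then repeat the argument with $u'$ in place of $u$.

Choose $g,g'\in G$ within distance $t$ of $x,u$ respectively. Join them by a path $\beta$ as in the hypothesis, of length at most $2cm$. We have $d_S(\pi g,x)\leq2t$ and $d_S(\pi g',x)\geq m-2t>m/2$. Let $\beta_0$ be the longest initial subpath whose vertices all project within distance $m/2$ of $x$.

Suppose that no vertex of $\beta_0$ is within distance $R_0$ of $Y$. Cut $\beta_0$ into at most $2cm/\ell+1$ pieces of length at most $\ell$. By (R6) and (R7), the projection moves by at most $\kappa$ between the ends of each piece. The same is true across the edge following $\beta_0$, whose initial vertex is not in $Y$. Therefore
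\[m/2-2t\leq\kappa\,(2cm/\ell+2)\leq m/8+2t,\]
contradicting $m>16t$. So some vertex of $\beta_0$ is within distance $R_0$ of $Y$, and we take $u'$ to be its projection. This proves the claim.

\medskip
Now let $\gamma$ be a geodesic with endpoints in $G$. Let $x$ be a vertex of $\gamma$ farthest from $G$, and put $t=d_S(x,G)$. We must bound $t$, so we may assume that $t\geq\max(R,\kappa)$.

On each side of $x$ we find a vertex $y$ of $\gamma$ and an element $z\in G$ with $d_S(x,z)\leq20t$. We also find a path from $y$ to $z$, of length at most $t+1$, each vertex of which is within distance $R$ of $G$ or at distance at least $2t$ from $x$.

If all vertices of $\gamma$ on this side are within distance $3t$ of $x$, let $y=z$ be the endpoint. Otherwise let $y$ be the first vertex at distance greater than $3t$ from $x$, and let $y'$ be the vertex before it. If $d_S(y',y)\leq16t$, use a shortest path of $S$-edges from $y$ to $G$. If not, then $y'$ and $y$ lie in a common peripheral coset. The claim gives a point $u'$ of that coset, within distance $16t$ of $y'$ and within distance $R$ of some $z\in G$. Go from $y$ to $u'$ by one edge, and then to $z$ by $S$-edges.

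Join the two elements $z$ by a path as in the hypothesis, of length at most $40ct$. Altogether we get a path of length at most $44ct$ between the two vertices $y$, all of whose vertices are at distance at least $t-R$ from $x$. By (R6),
\[t-R\leq\nu\big(1+\log_2(44ct)\big),\]
which bounds $t$ independently of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $G\leq\Gamma$ be algebraically closed. If $G$ contains no non-abelian free subgroup, then by (R1) it is finite, parabolic, or virtually cyclic, and so it is relatively quasiconvex.

Otherwise take $\Sigma$ from Proposition \ref{lipschitz}. Each element of $\Sigma$ is represented by a path of bounded length consisting of $S$-edges and at most one peripheral edge. Every vertex of this path is a bounded distance from one of its ends. Concatenating such paths along shortest $\Sigma$-words verifies the hypothesis of Lemma \ref{criterion}.
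\end{proof}

\end{document}
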